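\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,times}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\TFNP}{\mathsf{TFNP}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\PV}{\mathsf{PV}}
\newcommand{\TF}{\mathsf{TF}}
\newcommand{\SOT}{\mathsf{S}^1_2}
\newcommand{\LIND}{\mathsf{LIND}}
\newcommand{\LLIND}{\mathsf{LLIND}}
\newcommand{\BB}{\mathsf{BB}}
\newcommand{\UB}{\mathsf{UB}}
\newcommand{\LB}{\mathsf{LB}}
\newcommand{\Sat}{\mathsf{Sat}}
\newcommand{\Dense}{\mathsf{Dense}}
\newcommand{\sSig}{\mathsf{s}\Sigma^b}
\newcommand{\bd}{\mathsf{b}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
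\newtheorem*{problem}{Open Problem}

\title{True Total Search Principles Cannot Prove $\NP\not\subseteq\coNP/\poly$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unprovability results for lower bounds against co-nondeterministic circuits have relied on a weakness of the theories involved: they cannot prove that any hard $\NP$ search problem is total. We remove this weakness and show that the lower bounds stay unprovable. Let $\TF$ be the theory of \emph{all true} $\forall\Sigma^b_1$ sentences. It states the totality of every problem in $\TFNP$ and contains the $\forall\Sigma^b_1$ consequences of every sound theory. All our results are unconditional.
\begin{enumerate}[label=(\alph*)]
\item $\NP\subseteq\coNP/\poly$ is consistent with $\TF$. More generally, $\Sigma^p_{i+1}\subseteq\Pi^p_{i+1}/\poly$ is consistent with all true $\forall\Sigma^b_{i+1}$ sentences. This quantifier complexity is optimal.
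\item The consistency survives $\NP$ induction of length $\log^*n$. For any iterated logarithm in place of $\log^*$, it is equivalent to consistency with the whole of $\mathsf{T}_2+\TF$.
\item $\TF$ with double-length induction for strict $\Sigma^b_1$ formulas proves no worst-case subexponential co-nondeterministic lower bound for $\NP$. In contrast, $\TF$ with sharply bounded replacement proves every true one.
\item Relative to an oracle, true universal sentences and any unbounded amount of $\NP$ induction prove that $\P$ has cubic-size circuits. This is an obstacle to extending the Kraj\'i\v{c}ek--Oliveira theorem to $\SOT$.
\end{enumerate}
The main tool is a lower bound for Student-Teacher games with a nondeterministic Student.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context and Motivation}

Theories of bounded arithmetic, such as $\PV_1$ and Buss's $\mathsf{S}^i_2$ and $\mathsf{T}^i_2$ \cite{Bus86,KPT91}, formalise a large part of complexity theory. A central aim of the area is to show that they cannot prove its main conjectures \cite{Oli25}. The usual tool is a witnessing theorem, which turns a proof into a strategy for the Student in a Student-Teacher game \cite{KPT91}.

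For $\NP$ versus $\coNP$, an early result of Kraj\'i\v{c}ek and Pudl\'ak \cite{KP90} shows that $\PV_1$ does not prove superpolynomial Extended Frege lower bounds, in one formalisation. Building on Kraj\'i\v{c}ek \cite{Kra11}, Pich and Santhanam \cite{PS21} showed that $\PV_1$ cannot prove that an $\NP$ language is hard on average for co-nondeterministic circuits of size $2^{n^\delta}$. Li and Oliveira \cite{LO23} showed that the true $\forall\Sigma^b_i$ sentences cannot prove such a separation of $\Sigma^p_{i+1}$ from $\Pi^p_{i+1}$. Je\v{z}il and Tsintsilidas \cite{JT26} studied the number of rounds and of parallel queries in Student-Teacher games, and extended the Pich--Santhanam theorem to $\PV_1+\LLIND(\sSig_1)$. They asked for such results in stronger theories. There are also conditional results on the difficulty of finding hard tautologies \cite{Kra14}.

These circuit lower bounds are average-case and subexponential, so they are much stronger than the conjecture $\NP\not\subseteq\coNP/\poly$. There is a second objection, made by Khaniki, Pich and Sokolov \cite[Section 1.2]{KPS26}. The theories $\PV_1$ and $\SOT$ prove a search problem total only if it is solvable in polynomial time. They are therefore poorly suited to reasoning about $\NP$ statements, and unprovability in them need not be a barrier in practice. A lower bound proof may well use the pigeonhole principle, a parity argument or a local optimum. We answer this objection by granting every true principle of this kind at once.

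A parallel line of work concerns upper bounds. Kraj\'i\v{c}ek and Oliveira \cite{KO17} proved that $\PV_1$ does not prove $\P\subseteq\mathsf{SIZE}[n^k]$; see also \cite{CKKO21}. This was extended to $\PV_1+\BB(\Sigma^b_1)$ in \cite{JT26}, where it is noted that even logarithmically many rounds seem hard to handle. The case of $\SOT$ is Open Problem 5.1 of \cite{Oli25}.

\paragraph{Our Contributions.}
\begin{enumerate}
\item \textbf{Consistency of a collapse:} we construct a model of all true $\forall\Sigma^b_1$ sentences in which $\NP\subseteq\coNP/\poly$, and do the same at every level of the polynomial hierarchy.
\item \textbf{The role of induction and replacement:} we determine how far the result extends along the hierarchies of \cite{JT26} before it becomes a statement about all of bounded arithmetic.
\item \textbf{A barrier for upper bounds:} we show that, relative to an oracle, the Kraj\'i\v{c}ek--Oliveira theorem fails for every unbounded number of rounds.
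\item \textbf{Nondeterministic Students:} we prove a lower bound for Students who may solve arbitrary total search problems.
\end{enumerate}

\subsection{Our results}

\subsubsection{Consistency of a Collapse}

Let $\TF_i$ be the theory of all true $\forall\Sigma^b_{i+1}$ sentences, so that $\TF=\TF_0$. Let $\UB_{i,c}$ say that, at every sufficiently large length $n$, the standard $\Pi^p_{i+1}$-complete problem has $\Sigma^p_{i+1}$ circuits of size $n^c$. For $i=0$ it says that unsatisfiability has nondeterministic circuits of size $n^c$. The schemes $\LIND(\sSig_{i+1},\bd)$ and $\BB(\sSig_{i+1},\bd)$ of \cite{JT26} are induction and replacement for strict $\Sigma^b_{i+1}$ formulas up to $\bd(|x|)$. Formal definitions are in Section~\ref{sec:prelim}.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $i\ge0$ there is a constant $c$ such that
\[
\TF_i+\LIND(\sSig_{i+1},\log^*)+\UB_{i,c}
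\]
is consistent. In particular, the true $\forall\Sigma^b_1$ sentences do not prove $\NP\not\subseteq\coNP/\poly$.
\end{theorem}

The unprovable lower bound $\neg\UB_{i,c}$ is a weak one. It is worst-case, it has a fixed polynomial size bound, and it asserts hardness only at arbitrarily large lengths. The theory is strong. Already $\TF_0$ contains the pigeonhole, parity and local search principles for circuits, the soundness of every sound propositional proof system, and every true $\forall\Sigma^b_1$ theorem of set theory. It also proves parameter-free induction for strict $\Pi^b_2$ formulas, a scheme studied in \cite{Jer20}.

The theorem exhibits a logical difference between two conjectures. The statement that no \emph{deterministic} circuit of size $n^c$ finds satisfying assignments at a length $n\ge n_0$ is $\forall\Sigma^b_1$. If it is true, it holds in our model. Its co-nondeterministic analogue follows from no true $\forall\Sigma^b_1$ sentences. The level is optimal: the sentence denying $\Sigma^p_{i+1}$ circuits of size $n^c$ at all lengths $n\ge n_0$ is $\forall\Sigma^b_{i+2}$, so $\TF_{i+1}$ proves it whenever it is true.

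\subsubsection{Induction and Replacement}

The function $\log^*$ in Theorem~\ref{thm:main} can be replaced by any function that grows more slowly than every iterated logarithm. Reaching an iterated logarithm would settle the problem for the whole of Buss's hierarchy.

\begin{theorem}\label{thm:threshold}
Let $\bd$ be an iterated logarithm. Over $\TF_i+\UB_{i,c}$, each of the schemes $\BB(\sSig_{i+1},\bd)$ and $\LIND(\sSig_{i+1},\bd)$ proves induction for all bounded formulas. Hence $\TF_i$ with either scheme is consistent with $\UB_{i,c}$ if and only if $\TF_i+\mathsf{T}_2$ is.
\end{theorem}

In the formalisation used in \cite{PS21,JT26}, the lower bound is asserted at all large $n$ for which $2^n$ is a length. Here we can allow more induction. For a polynomial-time relation $W$ defining a $\Sigma^p_{i+1}$ language, let $\LB(W,\delta,n_0)$ be the \emph{worst-case} lower bound of size $2^{n^\delta}$ for its complement, in this formalisation.

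\begin{theorem}\label{thm:subexp}
For every $i\ge0$, every such $W$, every rational $\delta\in(0,1)$ and every $n_0$:
\begin{enumerate}[label=(\alph*)]
\item $\TF_i+\LLIND(\sSig_{i+1})\nvdash\LB(W,\delta,n_0)$;
\item $\TF_i+\BB(\Sigma^b_{i+1})\vdash\LB(W,\delta,n_0)$ if and only if $\LB(W,\delta,n_0)$ is true.
\end{enumerate}
\end{theorem}

For polynomial-time machines, part (a) strengthens the results of \cite{PS21,JT26} in both the theory and the sentence. Part (b) shows that, over $\TF_i$, replacement is all that is missing.

\subsubsection{Circuit Upper Bounds}

For an oracle $A$, let $\mathsf{True}(A)$ be the set of universal $\PV(A)$-sentences true in $(\N,A)$.

\begin{theorem}\label{thm:oracle}
Let $\bd$ be an unbounded bound function. There is an oracle $A$ such that, for every $\PV(A)$-predicate $f$ and some constant $c$, the theory $\mathsf{True}(A)+\LIND(\sSig_1(A),\bd)$ proves that $f$ has $A$-oracle circuits of size $cn^3$ at every length $n\ge1$.
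\end{theorem}

Thus an argument that relativises and tolerates true universal axioms cannot solve Open Problem 5.1 of \cite{Oli25}. It cannot even handle the weakest induction levels above $\PV_1$ considered in \cite{JT26}.

\subsubsection{Student--Teacher Games}

The proofs in \cite{PS21,LO23,JT26} turn the Student into an algorithm for a hard problem. A Student extracted from $\TF$ may call solvers for arbitrary $\TFNP$ problems, and a solver may return any valid solution. So there is no deterministic algorithm to extract.

Instead we defeat the Student directly. If $\NP\subseteq\coNP/\poly$, the standard model proves Theorem~\ref{thm:main} for $i=0$. Otherwise we use hard instances to build a small nondeterministic circuit that accepts the formulas the Student will ask about, although the Student sees the circuit before asking. The circuit holds many unsatisfiable instances, arranged as in Lamport's signatures \cite{Lam79}. A query is much shorter than the circuit, so one query is made for a large set of such circuits. We then replace a few instances by satisfiable ones, so that the circuit accepts this query, while keeping the set large. The choice of a popular short output is an idea of Fortnow and Santhanam \cite{FS11}, and the use of a nearly uniform coordinate is in the spirit of Drucker \cite{Dru15}.

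To obtain the collapse at all large lengths, we must also handle long formulas that talk about the circuits for shorter lengths. We show that a nondeterministic Student can simulate the entire construction for the largest length. This lets us remove the lengths one at a time.

\subsection{Open Problems}

We do not solve the unrelativised Open Problem 5.1, nor the question from \cite{JT26} of separating $\mathsf{T}^i_2$ from $\mathsf{S}^i_2+\BB(\Sigma^b_{i+1})$ when the polynomial hierarchy is infinite. Our results raise two further questions.

\begin{problem}
Is $\TF_0+\mathsf{T}_2$ consistent with $\NP\subseteq\coNP/\poly$? By Theorem~\ref{thm:threshold}, it suffices to handle replacement up to one iterated logarithm.
\end{problem}

\begin{problem}
Our circuits are non-uniform. Is $\PV_1$ consistent with $\NP=\coNP$?
\end{problem}

\subsection{Organisation}

\begin{enumerate}
\item Section~\ref{sec:prelim} defines the theories and sentences.
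\item Section~\ref{sec:games} proves the lower bound for nondeterministic Students.
\item Section~\ref{sec:witnessing} proves the corresponding witnessing theorem.
\item Section~\ref{sec:unprov} derives Theorems~\ref{thm:main}, \ref{thm:threshold} and \ref{thm:subexp}.
\item Section~\ref{sec:oracle}, which is independent of the rest, proves Theorem~\ref{thm:oracle}.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

For background on bounded arithmetic see \cite{Bus86,Kra95}. Until the end of Section~\ref{sec:unprov} we fix $i\ge0$ and a $\Sigma^p_i$-complete set $O$, with $O=\emptyset$ for $i=0$. Polynomial time is relative to $O$, and circuits may contain $O$-gates. The \emph{size} of a circuit is the length of its description. Logarithms are binary.

We use the language of the universal theory $\PV_{i+1}$, which has symbols for the polynomial-time functions. Over $\PV_{i+1}$, the strict $\Sigma^b_{i+1}$ formulas are equivalent to the formulas $\exists y\le t\;\theta$ with $\theta$ open, and we identify the two classes.

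\begin{definition}[Theories]
$\TF_i$ is the set of all sentences $\forall\bar x\,\exists y\le t(\bar x)\;\theta(\bar x,y)$, with $\theta$ open, that are true in $\N$. A \emph{bound function} is a nondecreasing $\PV$-function $\bd$ with $\bd(x)\le x$. The schemes $\LIND(\sSig_{i+1},\bd)$ and $\BB(\sSig_{i+1},\bd)$ consist, respectively, of the universal closures of
\begin{gather*}
\psi(0)\land\forall u<\bd(|x|)\,\big(\psi(u)\to\psi(u+1)\big)\to\psi(\bd(|x|)),\\
\forall u\le\bd(|x|)\,\exists y\le t\;\psi(u,y)\to\exists w\,\forall u\le\bd(|x|)\;\psi(u,w_u),
\end{gather*}
for strict $\Sigma^b_{i+1}$ formulas $\psi$ with parameters. The scheme $\LLIND$ is $\LIND$ with $\bd(x)=|x|$, and $\BB(\Sigma^b_{i+1})$ is $\BB$ with $\bd(x)=x$.
\end{definition}

The theory $\TF_i$ contains all true universal sentences, hence $\PV_{i+1}$ and $\mathsf{T}^i_2$. It proves all true $\forall\Sigma^b_{i+1}$ sentences, strict or not, because the strict form of such a sentence is also true and implies it.

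Put $|x|_0=x$ and $|x|_{l+1}=\big||x|_l\big|$. The functions $|x|_l$ are the \emph{iterated logarithms}. A bound function $\bd$ is \emph{very slow} if, for every $l$, we have $\bd(x)\le|x|_l$ for all large $x$. An example is $\log^*$.

Let $W(\varphi,y)$ be a polynomial-time relation with $|y|$ polynomially bounded in $|\varphi|$. If $W(\varphi,y)$ holds, we call $y$ a \emph{solution} of $\varphi$. The main example is $\Sat(\varphi,y)$, which says that $y$ satisfies the circuit coded by $\varphi$. Codes can be padded to any greater length. For a nondeterministic circuit $D$, a \emph{$D$-proof} of $\varphi$ is a string $z$ with $D(\varphi,z)=1$, and $D$ \emph{accepts} $\varphi$ if there is one.

\begin{definition}[Sentences]
$D$ is \emph{correct for $W$ at length $n$} if every $\varphi\in\{0,1\}^n$ has a solution or a $D$-proof, but not both. We define
\begin{align*}
\UB_{i,c}&:=\exists N_0\,\forall N\ge N_0\,\exists D\text{ of size}\le|N|^c\ \big(D\text{ is correct for }\Sat\text{ at length }|N|\big),\\
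\LB(W,\delta,n_0)&:=\forall N\text{ with }n=||N||\ge n_0\ \ \forall D\text{ of size}\le2^{\lfloor n^\delta\rfloor}\ \big(D\text{ is not correct for }W\text{ at length }n\big).
\end{align*}
\end{definition}

Thus $\UB_{i,c}$ is true for some $c$ exactly when $\Sigma^p_{i+1}\subseteq\Pi^p_{i+1}/\poly$.

We use two known results. The first is the set lower bound protocol, with its error reduced and its coins fixed by advice. It holds relative to any oracle.

\begin{lemma}[Goldwasser--Sipser \cite{GS86}]\label{lem:gs}
For every $p$ there is a nondeterministic circuit $\Dense$ of size $\poly(p)$ with the following property. Let $F$ be a nondeterministic circuit of size at most $p$ and let $e\le p$. If $F$ accepts at least a $2^{-e}$ fraction of its inputs, then $\Dense$ accepts $(F,e)$. If $F$ accepts less than a $2^{-e-1}$ fraction, then $\Dense$ rejects $(F,e)$.
\end{lemma}

\begin{theorem}[{Avigad \cite[Theorems 3.2 and 3.3]{Avi02}}]\label{thm:avigad}
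Every consistent universal theory has a model $M$ with the following property. If $\theta$ is open, with parameters, and $M\models\forall\bar x\,\exists y\,\theta(\bar x,y)$, then there are terms $t_1,\dots,t_k$ with parameters such that $M\models\forall\bar x\bigvee_l\theta(\bar x,t_l(\bar x))$.
\end{theorem}

\section{Student-Teacher Games}\label{sec:games}

\subsection{Nondeterministic Students}

Fix a relation $W$, lengths $n_1<\dots<n_d$ and size bounds $s_1,\dots,s_d$. We call $1,\dots,d$ the \emph{levels}. In the following game, the Teacher claims to have a correct circuit for each level.

\begin{definition}\label{def:game}
A \emph{board} is a tuple $(D_1,\dots,D_d)$, where $D_j$ is a nondeterministic circuit of size at most $s_j$ on inputs of length $n_j$. A \emph{move} consists of a \emph{work string} and one of the following:
\begin{itemize}
\item a \emph{pass}, to which the answer is empty;
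\item a \emph{query} $(j,\varphi)$ with $\varphi\in\{0,1\}^{n_j}$, to which an answer is a solution or a $D_j$-proof of $\varphi$;
\item a \emph{conflict} at level $j$, that is, some $\varphi\in\{0,1\}^{n_j}$ together with both a solution and a $D_j$-proof. A conflict ends the play.
\end{itemize}
A \emph{play} is an alternating sequence of moves and answers. A \emph{Student} is a deterministic circuit which, given a board and a play ending in a move, decides whether that move is \emph{legal}. A play is legal if all its moves are. The Student \emph{wins in $r$ moves} if, on every board,
\begin{enumerate}[label=(\roman*)]
\item every legal play that is empty or ends in an answer can be continued by a legal move, and
\item no legal play has more than $r$ moves.
\end{enumerate}
\end{definition}

So a winning Student may have many legal moves, and however they are chosen, the play reaches a conflict or an unanswerable query. For $d=0$ the only moves are passes, and no Student wins.

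\subsection{Removing a Level}

Call a nondeterministic circuit on $m$-bit inputs \emph{sound} if it accepts only unsatisfiable strings.

\begin{lemma}\label{lem:core}
Let $Q\ge m$ be sufficiently large, and suppose that no circuit of size at most $Q^3$ is correct for $\Sat$ at length $m$. Then there is a nonempty set $H$ of unsatisfiable $m$-bit strings such that every sound circuit of size at most $Q$ accepts fewer than $|H|/4$ elements of $H$.
\end{lemma}

\begin{proof}
Start with all unsatisfiable $m$-bit strings. While some sound circuit of size at most $Q$ accepts a quarter of the remaining strings, remove the strings it accepts. If the set became empty, this would happen within $3m$ rounds, since $(3/4)^{3m}<2^{-m}$. The disjunction of the circuits used would then be correct and have size at most $Q^3$. So the process stops at a set $H$ as required.
\end{proof}

The next theorem is the core of the paper.

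\begin{theorem}\label{thm:remove}
There are constants $c_0$ and $C$ for which the following holds. Let $d\ge1$, $n=n_d$ and $m\ge2$, and suppose that
\begin{enumerate}[label=(\alph*)]
\item $s_d\ge(rnm)^{c_0}$;
\item $P$ bounds $s_1,\dots,s_d$ and the sizes of circuits deciding $W$ at the lengths $n_1,\dots,n_d$;
\item no circuit of size at most $P^C$ is correct for $\Sat$ at length $m$.
\end{enumerate}
If a Student $S$ of size at most $P$ wins the game on levels $1,\dots,d$ in $r$ moves, then a Student $S'$ of size at most $(2^rP)^C$ wins the game on levels $1,\dots,d-1$ in $2^r$ moves.
\end{theorem}

\begin{proof}
Put $\lambda=3n+2$, $\Delta=r\lambda$ and $G=8\Delta$. By (a) and (b), the numbers $d,r,n,m$ are at most $P$.

\paragraph{The circuit for level $d$.}
A \emph{coordinate} is a tuple $\gamma=(t,k,\beta,g)\in[r]\times[n]\times\{0,1\}\times[G]$. It belongs to \emph{block} $t$ and to the \emph{group} $(t,k,\beta)$. Let $X=(x_\gamma)$ assign an $m$-bit string to every coordinate. We define a circuit $D(X)$ by specifying its proofs. A $D(X)$-proof of $\varphi=\varphi_1\dots\varphi_n$ is a tuple $(t;g_1,y_1,\dots,g_n,y_n)$ such that
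\[
\Sat\big(x_{(t,k,\varphi_k,g_k)},\,y_k\big)\qquad\text{for all }k\in[n].
\]
We choose $c_0$ so that $D(X)$ has size at most $(rnm)^{c_0}$.

A \emph{planting} $\rho$ is a partial assignment of $m$-bit strings to coordinates. Coordinates outside its domain are \emph{free}. A \emph{signature of $\varphi$ in block $t$} is a planting that puts one satisfiable string into each of the $n$ groups $(t,k,\varphi_k)$ and is undefined elsewhere. Satisfying assignments for these strings form a $D(X)$-proof of $\varphi$, for every $X$ extending the signature.

\paragraph{Dense sets of boards.}
Each coordinate $\gamma$ will have a list $\Lambda_\gamma(1),\dots,\Lambda_\gamma(L)$ of unsatisfiable strings, where $L$ is a power of two. For a planting $\rho$ and a vector $u$ of indices from $[L]$, one for each free coordinate, let $X(\rho,u)$ extend $\rho$ by $x_\gamma=\Lambda_\gamma(u_\gamma)$.

A \emph{transcript} $\tau$ is a sequence of at most $r$ passes and queries with their answers, but without work strings. Its last answer may be missing. Given $D_1,\dots,D_{d-1}$, define
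\[
E(\tau,\rho)=\big\{u:\ \text{some work strings make $\tau$ a legal play of $S$ on }(D_1,\dots,D_{d-1},D(X(\rho,u)))\big\}.
\]
Let $\mu(\tau,\rho)$ be the density of this set among all vectors $u$. The set is accepted by a nondeterministic circuit of size $\poly(P,L)$. This circuit can be written down in polynomial time from $S$, the circuits for $W$, $D_1,\dots,D_{d-1}$, $\tau$, $\rho$, and the lists of the \emph{free} coordinates. We say that $(\tau,\rho)$ \emph{passes test $e$} if $\Dense$ accepts this circuit and $e$. By Lemma~\ref{lem:gs},
\begin{equation}\label{eq:test}
\mu(\tau,\rho)\ge2^{-e}\ \Longrightarrow\ (\tau,\rho)\text{ passes test }e\ \Longrightarrow\ \mu(\tau,\rho)\ge2^{-e-1}.
\end{equation}

Consider a tuple $\pi=(D_1,\dots,D_{d-1},\tau,\rho,\gamma,e)$ with $\gamma$ free and $e\le\Delta$. Let $J_\pi$ be the nondeterministic circuit that accepts $x\in\{0,1\}^m$ when $(\tau,\rho\cup\{\gamma\mapsto x\})$ passes test $e$. Note that $J_\pi$ does not depend on $\Lambda_\gamma$.

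There are at most $2^{P'}$ tuples $\pi$, where $P'=P^{O(1)}$ does not depend on $L$. Let $L$ be the least power of two that is at least $8P'$. Then the circuits $J_\pi$ have size at most some $Q=P^{O(1)}$, whatever the lists contain. We choose $C$ so that $P^C\ge Q^3$, and take $H$ from Lemma~\ref{lem:core}.

\begin{claim}\label{cl:lists}
The lists can be chosen from $H$ so that, for every $\pi$, if $J_\pi$ accepts at least half of the entries of $\Lambda_\gamma$, then it accepts a satisfiable string.
\end{claim}

\begin{proof}
Choose all entries independently and uniformly from $H$. Fix $\pi$ and condition on all lists except $\Lambda_\gamma$. This determines $J_\pi$. If $J_\pi$ is sound, it accepts each entry of $\Lambda_\gamma$ with probability less than $1/4$. By Hoeffding's inequality it accepts half of them with probability at most $\exp(-L/8)\le\exp(-P')$. A union bound over $\pi$ finishes the proof.
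\end{proof}

Fix such lists. The next claim plants a signature at a small cost in density.

\begin{claim}\label{cl:plant}
Suppose that $\mu(\tau,\rho)\ge2^{-e}$, that $e+2n\le\Delta$, and that all of block $t$ is free. Then every $\varphi\in\{0,1\}^n$ has a signature $\sigma$ in block $t$ with $\mu(\tau,\rho\cup\sigma)\ge2^{-e-2n}$.
\end{claim}

\begin{proof}
We plant one string in each group $(t,k,\varphi_k)$ in turn, losing a factor of at most $4$ each time. Let $\rho'$ be the current planting, with $\mu(\tau,\rho')\ge2^{-e'}$ and $e'\le\Delta-2$. Let $u$ be uniform in $E(\tau,\rho')$. By subadditivity of the Shannon entropy $\mathrm{Ent}$,
\[
\sum_{\gamma\text{ free}}\big(\log L-\mathrm{Ent}(u_\gamma)\big)\le e'\le\Delta .
\]
The next group has $G=8\Delta$ free coordinates. So one of them, say $\gamma$, has $\log L-\mathrm{Ent}(u_\gamma)\le1/8$. Let
\[
B=\big\{v\in[L]:\ \mu\big(\tau,\rho'\cup\{\gamma\mapsto\Lambda_\gamma(v)\}\big)<2^{-e'-1}\big\}.
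\]
Then $\Pr[u_\gamma\in B]\le|B|/(2L)$. If $|B|\ge L/2$, then $u_\gamma$ is at statistical distance at least $1/4$ from uniform. Pinsker's inequality would give $\log L-\mathrm{Ent}(u_\gamma)\ge1/(8\ln2)>1/8$. Hence $|B|<L/2$.

By \eqref{eq:test}, the circuit $J_\pi$ for $\tau,\rho',\gamma$ and $e'+1$ accepts more than half of the entries of $\Lambda_\gamma$. By Claim~\ref{cl:lists} it accepts a satisfiable $x$. By \eqref{eq:test} again, $\mu(\tau,\rho'\cup\{\gamma\mapsto x\})\ge2^{-e'-2}$.
\end{proof}

\paragraph{The new Student.}
On the board $(D_1,\dots,D_{d-1})$, the Student $S'$ maintains a \emph{state}. This is a sequence of \emph{entries} $(q_t,a_t,\rho_t)$ for $t=1,\dots,h$, where $q_t$ is a pass or a query, $a_t$ is an answer and $\rho_t$ is a planting. Put $\rho_0=\emptyset$ and $\tau_t=q_1a_1\dots q_ta_t$. Some entries are \emph{signed}. In a signed entry, $q_t=(d,\varphi)$, the planting $\rho_t$ adds to $\rho_{t-1}$ a signature of $\varphi$ in block $t$, and $a_t$ is a proof formed from that signature. In all other entries $\rho_t=\rho_{t-1}$.

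The initial state is empty. In a state with $h$ entries, put $\tau=\tau_h$, $\rho=\rho_h$ and $e=h\lambda$. The legal moves of $S'$ are as follows.

\begin{description}
\item[Advance.] Choose a pass or query $q$ such that $(\tau q,\rho)$ passes test $e+n+1$.

If $q$ is a pass or a query at a level below $d$, make the move $q$, receive the answer $a$, and append $(q,a,\rho)$.

If $q=(d,\varphi)$, also choose a signature $\sigma$ of $\varphi$ in block $h+1$, with satisfying assignments, such that $(\tau q,\rho\cup\sigma)$ passes test $e+3n+1$. Append the resulting signed entry, and pass.

\item[Rewind.] Choose a signed entry $t$, with $q_t=(d,\varphi)$, and a solution $y$ of $\varphi$. Replace this entry by the unsigned entry $(q_t,y,\rho_{t-1})$, delete all later entries, and pass.

\item[Stop.] Announce a conflict at a level below $d$.
\end{description}

The work string records all choices, including the witnesses for $\Dense$. So the current state and the legality of a move can be computed from the play.

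\paragraph{The invariant.}
In every reachable state, for $1\le t\le h$,
\begin{equation}\label{eq:inv}
\mu(\tau_{t-1}q_t,\rho_{t-1})\ge2^{-t\lambda}\qquad\text{and}\qquad\mu(\tau_t,\rho_t)\ge2^{-t\lambda}.
\end{equation}
To see this, note that each answer $a_t$ is valid on all boards arising from $\rho_t$, so $E(\tau_t,\rho_t)=E(\tau_{t-1}q_t,\rho_t)$. After Advance, both inequalities for the new entry follow from \eqref{eq:test}, since $e+3n+2=(h+1)\lambda$. After Rewind, the first inequality for entry $t$ is unchanged and implies the second.

In particular $E(\tau,\rho)\neq\emptyset$. So $S$ has a legal play with $h$ answered moves, which it can continue. Hence $h\le r-1$. It follows that block $h+1$ exists and is free, and that $e+\lambda\le\Delta$.

\paragraph{$S'$ can always move.}
For each $u\in E(\tau,\rho)$, take a legal play of $S$ with transcript $\tau$ and a legal next move. There are three cases.

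If one of these moves is a conflict at a level below $d$, then Stop is legal.

Suppose one of them is a conflict at level $d$. Then some $\varphi$ has both a solution and a $D(X(\rho,u))$-proof. Free coordinates hold unsatisfiable strings, so this proof uses only planted strings, all from one block $t$. These strings form a single signature. Therefore entry $t$ is signed and $q_t=(d,\varphi)$, and Rewind is legal.

Otherwise $E(\tau,\rho)$ is covered by the sets $E(\tau q,\rho)$, where $q$ ranges over the pass and all queries. There are at most $1+\sum_j2^{n_j}\le2^{n+1}$ choices of $q$. So some $q$ has $\mu(\tau q,\rho)\ge2^{-(e+n+1)}$. If $q=(d,\varphi)$, Claim~\ref{cl:plant} gives a signature $\sigma$ in block $h+1$ with $\mu(\tau q,\rho\cup\sigma)\ge2^{-(e+3n+1)}$. By \eqref{eq:test}, Advance is legal.

\paragraph{$S'$ makes at most $2^r$ moves.}
Associate with a state the binary word of length $h$ that has a $1$ at the entries produced by Rewind. Advance appends a $0$. Rewind changes a $0$ to a $1$ and deletes the rest of the word. Both strictly increase the word in the lexicographic order in which a word precedes its extensions. There are $2^r-1$ words of length at most $r-1$, so every legal play has at most $2^r$ moves.

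Each move is checked by a circuit of size $P^{O(1)}$. Enlarging $C$ if necessary, $S'$ has size at most $(2^rP)^C$.
\end{proof}

\begin{corollary}\label{cor:nostudent}
Suppose that $\Sigma^p_{i+1}\not\subseteq\Pi^p_{i+1}/\poly$, and let $\bd$ be very slow. Let $W=\Sat$, $n_j=m^{2^j}$ and $s_j=n_j^{3c_0}$. For all $d$ and $k$ there are infinitely many $m$ for which no Student of size at most $m^k$ wins the game on $d$ levels in $\bd(m^k)^k+k$ moves.
\end{corollary}

\begin{proof}
Put $r_d=\bd(m^k)^k+k$ and $r_{j-1}=2^{r_j}$. Since $\bd$ is very slow, $r_d\le|m|_{2d}$ for large $m$, and so all of $r_0,\dots,r_d$ are at most $m$. Thus condition (a) of Theorem~\ref{thm:remove} holds at every level.

Let $P_d\ge m^k$ be a fixed power of $m$ satisfying (b), and put $P_{j-1}=(mP_j)^C$. Then $P_0$ is a fixed power of $m$. By the assumption, for infinitely many $m$ no circuit of size $P_0^C$ is correct for $\Sat$ at length $m$. For such $m$, applying Theorem~\ref{thm:remove} $d$ times turns a winning Student into one that wins with no levels, which is impossible.
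\end{proof}

\section{Witnessing Theorems}\label{sec:witnessing}

We now extract a Student from a proof. The treatment of induction follows the method of saturated models used in \cite{Avi02,JT26}.

Fix $W$ and a bound function $\bd$. Let $j$ range either over $\{1\}$ or over all positive integers. For each $j$, let $n_j(\ell)$ and $s_j(\ell)$ be polynomially bounded and computable in polynomial time from $1^\ell$, with $n_j(\ell)$ strictly increasing in $j$ for $\ell\ge2$. Let $\Gamma$ be the following set of sentences in new constants $N$ and $D_j$:
\begin{itemize}
\item $|N|\ge k$, for each $k\in\N$;
\item $D_j$ has size at most $s_j(|N|)$ and is correct for $W$ at length $n_j(|N|)$, for each $j$.
\end{itemize}

\begin{theorem}\label{thm:witness}
If $\TF_i+\LIND(\sSig_{i+1},\bd)+\Gamma$ is inconsistent, then there are $d$ and $k$ with the following property. For all large $\ell$, a Student of size at most $\ell^k$ wins the game with lengths $n_j(\ell)$ and bounds $s_j(\ell)$, $j\le d$, in $\bd(\ell^k)^k+k$ moves.
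\end{theorem}

\begin{proof}
We introduce \emph{oracle symbols}. For each axiom $\forall\bar x\,\exists y\le t\;\theta$ of $\TF_i$ there is a symbol $\sigma_\theta(\bar x)$, bounded by $t(\bar x)$. For each $j$ there is a symbol $\alpha_j(N,\varphi)$, with a polynomial length bound large enough for answers at level $j$. An \emph{interpretation} assigns to these symbols arbitrary functions on $\N$ that obey the bounds.

Call a machine \emph{frugal} if it uses finitely many oracle symbols and if, under every interpretation, it runs in polynomial time and makes at most $\bd(p^k+k)^k+k$ calls to them on inputs of length $p$, for some constant $k$. Calls to $O$ are not counted. Frugal machines are closed under composition and definition by cases. Take a language with a symbol for every frugal machine. It includes the symbols of $\PV_{i+1}$ and the oracle symbols. Let $V$ be the set of universal sentences of this language that are true in $\N$ under every interpretation.

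Let $U$ consist of the following universal sentences, with the constants $N$ and $D_j$:
\begin{enumerate}[label=(\arabic*)]
\item $\forall\bar x\;\theta(\bar x,\sigma_\theta(\bar x))$, for each axiom of $\TF_i$;
\item $|N|\ge k$ for each $k$, and $D_j$ is a circuit of size at most $s_j(|N|)$ on inputs of length $n_j(|N|)$;
\item for all $\varphi$ of length $n_j(|N|)$, the value $\alpha_j(N,\varphi)$ is a solution or a $D_j$-proof of $\varphi$;
\item no $\varphi$ of length $n_j(|N|)$ has both a solution and a $D_j$-proof.
\end{enumerate}

\paragraph{$V\cup U$ is inconsistent.}
Otherwise take a model $M$ of $V\cup U$ as in Theorem~\ref{thm:avigad}. It satisfies $\TF_i$ and $\Gamma$. We show that it also satisfies the induction scheme, which contradicts the hypothesis.

Write the induction formula as $\exists y\,\chi(u,y)$, where $\chi$ is open, has parameters, and includes the bound on $y$. Suppose that $\chi(0,y_0)$ and the induction step hold in $M$. Then
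\[
M\models\forall u,y\,\exists y'\,\big(u<\bd(|x|)\land\chi(u,y)\to\chi(u+1,y')\big).
\]
By Theorem~\ref{thm:avigad} and definition by cases, $y'$ is given by a single frugal function $g(u,y)$ with parameters. Consider the machine that starts from $(0,y_0)$ and replaces $(u,y)$ by $(u+1,g(u,y))$ for as long as $u<\bd(|x|)$ and $\chi(u+1,g(u,y))$ hold. It is frugal, because $\chi$ bounds the intermediate values. Let $(u^*,y^*)$ be its output. The set $V$ contains the universal closure of
\[
\chi(0,y_0)\to\chi(u^*,y^*)\land u^*\le\bd(|x|)\land\big(u^*<\bd(|x|)\to\neg\chi(u^*+1,g(u^*,y^*))\big).
\]
Hence $u^*=\bd(|x|)$ in $M$, and $y^*$ witnesses the conclusion of the induction axiom.

\paragraph{The Student.}
By Herbrand's theorem there is a finite set $U_0$ of closed instances of sentences of $U$ such that $V\cup U_0$ is inconsistent. Let $d$ bound all indices $j$ that occur in $U_0$ or in its machines. For large $\ell$, interpret $N$ as $2^\ell-1$ and the $D_j$ as the circuits on the board.

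The Student evaluates all terms of $U_0$. This is a frugal computation on an input of length $\poly(\ell)$. A call $\sigma_\theta(\bar x)$ is made by a pass whose work string is any $y\le t(\bar x)$ with $\theta(\bar x,y)$. Such a $y$ exists because the axiom is true. A call $\alpha_j(N,\varphi)$ with $\varphi$ of length $n_j(\ell)$ is made by the query $(j,\varphi)$. Other calls to $\alpha_j$ return $0$, and repeated calls return their earlier value without a move.

If the evaluation finishes, extend the values obtained to an interpretation. It satisfies $V$ and the instances of (1), (2) and (3) in $U_0$. So an instance of (4) fails, and the Student announces the conflict it exhibits. Legality of moves is decided in time $\poly(\ell)$, and the number of moves is at most the number of calls plus one.
\end{proof}

\section{Unprovability Results}\label{sec:unprov}

\subsection{Consistency of the collapse}

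\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the theorem for any very slow $\bd$ in place of $\log^*$. If $\Sigma^p_{i+1}\subseteq\Pi^p_{i+1}/\poly$, then $\N$ is a model for a suitable $c$. So assume otherwise.

Take $W=\Sat$, $n_j(\ell)=\ell^{2^j}$ and $s_j=n_j^{3c_0}$ for all $j\ge1$. By Corollary~\ref{cor:nostudent} and Theorem~\ref{thm:witness}, the theory $\TF_i+\LIND(\sSig_{i+1},\bd)+\Gamma$ has a model $M$. Put $m=|N|$ and
\[
I=\{x\in M:\ |x|\le m^k\text{ for some }k\in\N\}.
\]
This is an initial segment of $M$, closed under all function symbols, and it contains every $D_j$. Bounded formulas are absolute between $I$ and $M$. So $I$ satisfies $\TF_i$, the induction scheme and $\Gamma$.

Let $n\ge m$ be a length in $I$. There is a least standard $j\ge1$ with $n\le n_j(m)$, and for this $j$ we have $n_j(m)\le n^2$. Pad inputs of length $n$ to length $n_j(m)$ and apply $D_j$. The resulting circuit has size at most $n^c$, for an absolute constant $c$. It is correct at length $n$ in $I$, since the required properties of padding are true universal sentences. Hence $I\models\UB_{i,c}$.
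\end{proof}

\subsection{Iterated logarithms}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Work in a model of $\TF_i+\UB_{i,c}$. Call a formula $\psi(\bar u)$ \emph{existential} if, for every $a$, it is equivalent for $\bar u\le a$ to a formula $\exists y\le t\;\theta(\bar u,y)$ with $\theta$ open and with parameters.

Existential formulas are closed under conjunction and bounded existential quantification. They are also closed under negation. Indeed, there is a polynomial-time function $F$, with parameters, such that $\exists y\le t\;\theta(\bar u,y)$ holds exactly when $F(\bar u)$ is satisfiable. Witnesses translate in both directions in polynomial time, so this equivalence follows from true universal sentences. Pad the values $F(\bar u)$, for $\bar u\le a$, to one large length, and let $D$ be correct at that length. Then $\neg\psi(\bar u)$ holds exactly when $F(\bar u)$ has a $D$-proof. It follows that every bounded formula is existential.

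Let $\bd(x)=|x|_l$. The scheme $\LIND(\sSig_{i+1},\bd)$ now gives induction up to $|x|_{l+1}$ for all bounded formulas $\psi$. So does $\BB(\sSig_{i+1},\bd)$. It collects, for each $u\le|x|_{l+1}$, a witness for $\psi(u)$ or for $\neg\psi(u)$. On this interval $\psi$ is then equivalent to an open formula, and $\PV_{i+1}$ proves open induction.

We finish by Solovay's shortening of cuts. Suppose that induction up to $|a|$ holds for all bounded formulas, and that $\psi(u)\to\psi(u+1)$ for $u<a$. For $k\le|a|$ put
\[
\chi(k):=\forall v,v'\le a\,\big(v\le v'\le v+2^k\land\psi(v)\to\psi(v')\big).
\]
Then $\chi(0)$ holds. Also $\chi(k)$ implies $\chi(k+1)$, using the intermediate point $\min(v',v+2^k)$. So $\chi(|a|)$ holds, and $\psi(0)\to\psi(a)$. Thus induction up to $a$ holds for all bounded formulas. Applying this $l+1$ times gives induction up to $x$. The last assertion of the theorem follows because $\mathsf{T}_2$ proves both schemes.
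\end{proof}

\subsection{Subexponential lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:subexp}]
(a) Suppose that the sentence is provable. The theory is sound, so the sentence is true. Apply Theorem~\ref{thm:witness} with one level, $\bd(x)=|x|$, $n_1(\ell)=|\ell|$ and $s_1=2^{\lfloor n_1^\delta\rfloor}$. Taking $\ell=2^n-1$, we get for all large $n$ a Student of size $2^{O(n)}$ who wins in $r=n^{O(1)}$ moves.

Let $n'=\lceil n^{2/\delta}\rceil$. Instances of $W$ of length $n'$ reduce in polynomial time to instances of $\Sat$ of one length $m=n^{O(1)}$. The lower bound at length $n'$ excludes circuits of size $2^{n^2}$. So, for large $n$, no circuit of size $2^{n^{3/2}}$ is correct for $\Sat$ at length $m$.

For large $n$, the hypotheses of Theorem~\ref{thm:remove} therefore hold with $d=1$ and $P=2^{O(n)}$. We obtain a Student who wins with no levels, a contradiction.

(b) A provable sentence is true. Conversely, suppose that $\LB(W,\delta,n_0)$ is true, and consider this statement:
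\begin{quote}
For all $N$ with $n=||N||\ge n_0$, all $D$ of size at most $2^{\lfloor n^\delta\rfloor}$, and every table listing a solution or a $D$-proof for each $\varphi\in\{0,1\}^n$, some $\varphi\in\{0,1\}^n$ has both.
\end{quote}
It is true, and it has the form of an axiom of $\TF_i$, since $2^n\le2|N|+1$. Now argue in the theory. If $D$ were correct, every $\varphi$ would have a solution or a $D$-proof. Replacement collects these into a table, and the axiom then contradicts the correctness of $D$.
\end{proof}

\section{Circuit Upper Bounds Relative to an Oracle}\label{sec:oracle}

As in Wilson's construction \cite{Wil85}, the oracle stores truth tables under secret keys. The new ingredient is a system of pointers that leads from an input on which a key fails to a later key. A finite injury argument keeps the number of keys small.

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
For $j\ge5$ put $N_j=2^{2^j}$. Choose a nondecreasing unbounded function $g$ with $1\le g(j)\le j$ such that $(g(j)+1)^{\log g(j)+1}\le\bd(N_j)$ for all large $j$.

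A \emph{task} is a pair $p=(j,a)$ with $1\le a\le g(j)$. It has \emph{level} $j$ and \emph{time} $t_p=N_j^a$. For $u\in\{0,1\}^{N_j}$, the computation $U_p(u)$ reads $u$ as a padded description of an oracle machine and an input. It runs the machine for $t_p$ steps and returns its output bit, or $0$ if there is none.

For each task the oracle has two parts, initially all zero.
\begin{itemize}
\item The \emph{table} bits $T_p(\kappa,u)$, for \emph{keys} $\kappa\in\{0,1\}^{3N_j}$, are stored at addresses of length $O(N_j)$.
\item The \emph{pointer} $R_p(u)$ consists of a number and a key. Its bits are stored at addresses padded to a length greater than $t_p$ and polynomial in $t_p$.
\end{itemize}
So $U_p(u)$ can read a pointer of a task $q$ only if $t_q<t_p$.

The \emph{tree} of $U_p(u)$ consists of this computation together with the trees of all $U_q(v)$ such that it reads a bit of $R_q(v)$. Times are powers of two, so a tree has depth at most $\log t_p$. It therefore makes at most $t_p^{\log t_p+1}\le2^{N_j/2}$ oracle queries in total.

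\paragraph{The construction.}
Initially all tasks are \emph{open}. At each step choose an open task $p$ of least time, and let $j$ be its level. Suppose this is the $\nu$-th time that $p$ is chosen.
\begin{enumerate}
\item Declare $p$ \emph{closed}, and declare all tasks of level above $j$ open. Call a computation \emph{protected} if it is in the tree of some $U_q(v)$ with $q$ closed.
\item Choose a key $\kappa_\nu$, not used for $p$ before, such that no protected computation reads any bit $T_p(\kappa_\nu,\cdot)$.
\item Set $T_p(\kappa_\nu,u):=U_p(u)$ for all $u$. For each $u$ such that no protected computation reads $R_p(u)$, set $R_p(u):=(\nu,\kappa_\nu)$.
\end{enumerate}
A step changes no protected computation. So the trees of a task do not change while it stays closed.

\paragraph{Each task is chosen few times.}
Consider the first step that chooses $p=(j,a)$. A task of level $l<j-\log g(j)$ has time at most $N_l^{g(j)}<N_j\le t_p$, so it is closed at that step. Only a step of lower level can reopen a task, so all these tasks stay closed forever.

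Let $K_l$ count the steps of level at most $l$ from this step on. A task of level $l\le j$ is chosen in at most $K_{l-1}+1$ of them. Hence $K_l+1\le(g(j)+1)(K_{l-1}+1)$, and $p$ is chosen fewer than $(g(j)+1)^{\log g(j)+1}$ times.

This also shows that a key is always available. The protected computations make at most $j^2\,2^{N_j}2^{N_j/2}$ queries, and fewer than $2^{N_j}$ keys have been used. Only finitely many tasks have time below any given bound, so every task is eventually closed forever. Let $A$ be the limit oracle.

\paragraph{Pointers lead to correct keys.}
We claim that the following holds after every step, for every closed $p$ and every $u$:
\begin{quote}
$(*)$\quad $R_p(u)=(\nu,\kappa_\nu)$ for some $\nu\ge1$, and $T_p(\kappa_{\nu'},u)=U_p(u)$ for every key $\kappa_{\nu'}$ of $p$ chosen so far with $\nu'\ge\nu$.
\end{quote}
The proof is by induction on the steps. A step that chooses another task and leaves $p$ closed preserves $(*)$. Consider a step that chooses $p$. If it writes $R_p(u)$, then $(*)$ is clear.

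Otherwise $R_p(u)$ is read in a tree of some closed task $q$, and $t_p<t_q$. Just before the last step that chose $q$, the task $p$ was closed, because $q$ had least time among the open tasks. So $(*)$ held for $p$ and $u$ at that moment. Since then, both $U_p(u)$ and the computation that reads $R_p(u)$ have been protected. So neither $U_p(u)$ nor $R_p(u)$ has changed, and every key chosen for $p$ since then has stored the same value at $u$. This proves $(*)$, which therefore holds for $A$.

\paragraph{The proof in the theory.}
Let $f$ be computed by an oracle machine in time $n^a$ for large $n$. For such $n$, let $j$ be least with $N_j\ge3n$, so that $N_j\le9n^2$ and $p=(j,a)$ is a task. For $|x|=n$, let $u_x$ describe this machine and $x$, and write $R_p(u_x)=(\nu(x),\kappa(x))$. Since $a$ is fixed, $\nu$ and $\kappa$ are $\PV(A)$-functions. For a key $\kappa$, let $C_\kappa$ be the oracle circuit $x\mapsto T_p(\kappa,u_x)$. It has size $O(n^3)$.

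By $(*)$ and the bound on the number of keys, the following are in $\mathsf{True}(A)$, for $|x|=|x'|=n$ beyond some standard threshold:
\[
\nu(x)\le\bd(N_j),\qquad\qquad\nu(x)\le\nu(x')\ \to\ C_{\kappa(x')}(x)=f(x).
\]
Apply $\LIND(\sSig_1(A),\bd)$ to the formula $\exists x\,(|x|=n\land\nu(x)\ge s)$, with induction variable $s\le\bd(N_j)$. This gives an $x'$ of length $n$ with $\nu(x')$ maximal. Then $C_{\kappa(x')}$ computes $f$ at length $n$. The finitely many smaller lengths are covered by true universal sentences, after increasing $c$.
\end{proof}

\begin{thebibliography}{CKKO21}

\bibitem[Avi02]{Avi02} J. Avigad. Saturated models of universal theories. \emph{Annals of Pure and Applied Logic} 118, 2002.

\bibitem[Bus86]{Bus86} S. Buss. \emph{Bounded Arithmetic}. Bibliopolis, 1986.

\bibitem[CKKO21]{CKKO21} M. Carmosino, V. Kabanets, A. Kolokolova and I. C. Oliveira. LEARN-uniform circuit lower bounds and provability in bounded arithmetic. \emph{FOCS}, 2021.

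\bibitem[Dru15]{Dru15} A. Drucker. New limits to classical and quantum instance compression. \emph{SIAM Journal on Computing} 44, 2015.

\bibitem[FS11]{FS11} L. Fortnow and R. Santhanam. Infeasibility of instance compression and succinct PCPs for NP. \emph{Journal of Computer and System Sciences} 77, 2011.

\bibitem[GS86]{GS86} S. Goldwasser and M. Sipser. Private coins versus public coins in interactive proof systems. \emph{STOC}, 1986.

\bibitem[Je\v{r}20]{Jer20} E. Je\v{r}\'abek. Induction rules in bounded arithmetic. \emph{Archive for Mathematical Logic} 59, 2020. arXiv:1809.10718.

\bibitem[JT26]{JT26} O. Je\v{z}il and D. Tsintsilidas. Parallelism and adaptivity in Student-Teacher witnessing. arXiv:2602.19934, 2026.

\bibitem[KO17]{KO17} J. Kraj\'i\v{c}ek and I. C. Oliveira. Unprovability of circuit upper bounds in Cook's theory PV. \emph{Logical Methods in Computer Science} 13, 2017.

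\bibitem[KP90]{KP90} J. Kraj\'i\v{c}ek and P. Pudl\'ak. Propositional provability and models of weak arithmetic. \emph{Computer Science Logic '89}, 1990.

\bibitem[KPS26]{KPS26} E. Khaniki, J. Pich and D. Sokolov. Efficient adversaries. arXiv:2611.37552, 2026.

\bibitem[KPT91]{KPT91} J. Kraj\'i\v{c}ek, P. Pudl\'ak and G. Takeuti. Bounded arithmetic and the polynomial hierarchy. \emph{Annals of Pure and Applied Logic} 52, 1991.

\bibitem[Kra95]{Kra95} J. Kraj\'i\v{c}ek. \emph{Bounded Arithmetic, Propositional Logic, and Complexity Theory}. Cambridge University Press, 1995.

\bibitem[Kra11]{Kra11} J. Kraj\'i\v{c}ek. On the proof complexity of the Nisan--Wigderson generator based on a hard $\NP\cap\coNP$ function. \emph{Journal of Mathematical Logic} 11, 2011.

\bibitem[Kra14]{Kra14} J. Kraj\'i\v{c}ek. On the computational complexity of finding hard tautologies. \emph{Bulletin of the London Mathematical Society} 46, 2014. arXiv:1212.1789.

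\bibitem[Lam79]{Lam79} L. Lamport. Constructing digital signatures from a one way function. Technical report, SRI International, 1979.

\bibitem[LO23]{LO23} J. Li and I. C. Oliveira. Unprovability of strong complexity lower bounds in bounded arithmetic. \emph{STOC}, 2023. arXiv:2305.15235.

\bibitem[Oli25]{Oli25} I. C. Oliveira. Meta-mathematics of computational complexity theory. \emph{SIGACT News}, 2025. arXiv:2504.04416.

\bibitem[PS21]{PS21} J. Pich and R. Santhanam. Strong co-nondeterministic lower bounds for NP cannot be proved feasibly. \emph{STOC}, 2021.

\bibitem[Wil85]{Wil85} C. Wilson. Relativized circuit complexity. \emph{Journal of Computer and System Sciences} 31, 1985.

\end{thebibliography}

\end{document}
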